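\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\title[Crossing layers and desingularization]{Crossing layers for the Allen--Cahn equation and the desingularization of minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

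\begin{document}

\begin{abstract}
Let $M$ be a nondegenerate immersed free boundary minimal surface in a bounded domain of $\R^3$, or in a compact three-manifold. Suppose that $M$ separates two phases and crosses itself transversally along double curves. We prove that $M$ is the limit interface of solutions of $\alpha^2\Delta u+u(1-u^2)=0$ with Neumann condition, defined for all small $\alpha$. The main step is a general desingularization theorem: $M$ is a limit of \emph{embedded} minimal surfaces of unbounded genus. No symmetry is assumed, the crossing angle may vary, and the double curves may end on the boundary. As an application, for generic metrics of positive Ricci curvature on $S^3$, every positive integer combination of two or more embedded minimal surfaces is a limit interface, and there is a sequence of connected embedded minimal surfaces that equidistributes without averaging.
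\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminary discussion}
Let $\Omega$ be the closure of a smooth bounded domain of $\R^3$, or any compact connected Riemannian three-manifold, with or without boundary. We consider
\begin{equation}\label{AC}
\alpha^2\Delta u+u(1-u^2)=0\quad\hbox{in }\Omega,\qquad \frac{\pp u}{\pp n}=0\quad\hbox{on }\pp\Omega .
\end{equation}
Put $W(u)=\frac14(1-u^2)^2$, $w(z)=\tanh(z/\sqrt2)$ and $\sigma_0=\int_\R w'^2$. The energy measure of a solution is
$$
\mu_\alpha=\Big(\frac\alpha2|\nabla u|^2+\frac1\alpha W(u)\Big)\,dV .
$$
By Hutchinson and Tonegawa \cite{HT}, bounded energy measures subconverge in the interior, as $\alpha\to0$, to $\sigma_0$ times a stationary integral varifold, the \emph{limit interface}. The converse question is which minimal surfaces, smooth or singular, occur in this way.

For nondegenerate embedded surfaces the answer is positive. We refer to Kohn and Sternberg \cite{KS} and Kowalczyk \cite{Ko} for segments in planar domains, to Pacard and Ritor\'e \cite{PR} for hypersurfaces, and to Agudelo, del Pino and Wei \cite{AdPW} for portions of complete minimal surfaces of finite total curvature in domains of $\R^3$. The last paper is our starting point. Embedded surfaces with multiplicity are obtained in \cite{dPKWY}, along sequences of $\alpha$. If the Morse index stays bounded, the limit is necessarily smooth and embedded in the interior \cite{TW,Gu}; see \cite{LPS,DDPS} for recent work at the boundary.

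The simplest singularity that two phases can form is a crossing of two sheets. In the plane it is modelled on the solutions with four ends \cite{DFP,KLP}. These are unstable, so placing them along a curve in $\R^3$ leads to resonance. We know of no earlier construction of crossing interfaces in dimension three without symmetry.

We take another route, through a geometric problem of independent interest: to approximate an immersed minimal surface by embedded ones, replacing each double curve by a row of small handles modelled on Scherk's singly periodic surface. This idea is due to Kapouleas \cite{K1} and Traizet \cite{Tr}. It has been carried out for many symmetric configurations, for instance in \cite{KL,KW}. A general theorem, for closed double curves, was announced by Kapouleas in \cite{K2} and discussed in \cite{K3}. It assumes nondegeneracy both of the surface and of the pieces into which the double curves cut it. As far as we know, its proof has not appeared. For the related problem of doubling without symmetry, see \cite{CS}.

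\subsection{Main results}
Let $\Sigma$ be a compact surface, not necessarily connected, let $\iota:\Sigma\to\Omega$ be a smooth immersion, and put $M=\iota(\Sigma)$. We assume:
\begin{itemize}
\item[(i)] $\iota^{-1}(\pp\Omega)=\pp\Sigma$.
\item[(ii)] No point has three preimages. The set $\Gamma$ of double points is not empty, and at each of them the two tangent planes are distinct.
\item[(iii)] $\Omega\setminus M$ is the disjoint union of two relatively open sets $S^+$ and $S^-$, which lie on opposite sides of $M$ at every point of $M\setminus\Gamma$.
\end{itemize}
The geometric assumptions are those of \cite{AdPW}:
\begin{itemize}
\item[(I)] $\iota$ is minimal and meets $\pp\Omega$ orthogonally.
\item[(II)] The only normal field $h\nu$ on $\Sigma$ with
$$
\Delta_\Sigma h+\big(|A_\Sigma|^2+\operatorname{Ric}(\nu,\nu)\big)h=0\ \hbox{ in }\Sigma,\qquad
\pp_nh=\la\nabla_\nu n,\nu\ra h\ \hbox{ on }\pp\Sigma
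$$
is zero. Here $n$ is the outer unit normal of $\pp\Omega$.
\end{itemize}
Then $\Gamma$ consists of $q\geq1$ disjoint curves. Each is closed, or is an arc orthogonal to $\pp\Omega$ at its endpoints.

\begin{theo}\label{T1}
Assume (i)--(iii) and (I)--(II). For every sufficiently small $\alpha>0$, problem \eqref{AC} has a solution $u_\alpha$ such that, as $\alpha\to0$,
$$
u_\alpha\to\pm1\ \hbox{ locally uniformly in }S^\pm,\qquad \mu_\alpha\rightharpoonup\sigma_0\,\mathcal H^2|_M .
$$
The zero set of $u_\alpha$ is a smooth surface whose Euler characteristic tends to $-\infty$.
\end{theo}

\begin{theo}\label{T2}
Under the same assumptions, for every large integer $m$ there is a smooth compact properly embedded minimal surface $M_m\subset\Omega$, orthogonal to $\pp\Omega$, with $\chi(M_m)=\chi(\Sigma)-2mq$. As $m\to\infty$, $M_m$ converges to $M$ as a varifold, and smoothly with multiplicity one away from $\Gamma$.
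\end{theo}

Theorem \ref{T2} needs no hypothesis on the pieces of $M\setminus\Gamma$. For generic metrics it can be iterated, which produces triple points and arbitrary multiplicities.

\begin{theo}\label{T3}
Let $\Omega$ be closed with $H_2(\Omega;\Z_2)=0$, for instance $\Omega=S^3$. The following hold for a $C^\infty$-generic metric of positive Ricci curvature.
\begin{itemize}
\item[(a)] Let $\Sigma_1,\dots,\Sigma_k$, $k\geq2$, be distinct closed embedded minimal surfaces, and let $n_i$ be positive integers. The varifold $\sum n_i\Sigma_i$ is a limit of connected embedded minimal surfaces. Moreover \eqref{AC} has solutions, for all small $\alpha$, with $\mu_\alpha\rightharpoonup\sigma_0\sum n_i\mathcal H^2|_{\Sigma_i}$.
\item[(b)] There are connected embedded minimal surfaces, with area tending to infinity, whose normalized area measures converge to the normalized volume of $\Omega$. The same is true with the volume replaced by the area measure of any closed embedded minimal surface.
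\end{itemize}
\end{theo}

Marques, Neves and Song \cite{MNS} proved equidistribution on average, and we use their theorem. Song and Zhou \cite{SZ} proved generic concentration along stable surfaces. In (b) the surface is unstable. We do not treat tangential intersections, general immersions with triple points, or higher dimensions.

The difficulty in Theorem \ref{T2} is that each handle can move in three directions, so the approximate kernel has dimension of order $m$. We keep these motions as unknowns and use a norm that controls the relative displacement of consecutive handles. In this norm the Hessian of the area has a uniformly bounded inverse. To prove it we cut Scherk's surface into half periods, which the Gauss map turns into hemispheres, an idea that goes back to Montiel and Ros \cite{MR}. The Hessian then has the saddle point structure studied by Brezzi \cite{Br}. Since nothing is lost in the inversion, a crude approximate solution suffices.

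Sections \ref{S2} and \ref{S3} collect what we need about $\Sigma$ and about Scherk's surfaces. Section \ref{S4} constructs the approximation. In Section \ref{S5} we prove the theorems assuming two propositions, whose proofs occupy Sections \ref{S6} and \ref{S7}.

\section{The Jacobi form with Robin boundary conditions}\label{S2}

We describe surfaces near $\Sigma$ as graphs $z\mapsto E(z,h(z))$. Here $h$ is a section of the normal line bundle, $E(z,0)=\iota(z)$, the curves $h\mapsto E(z,h)$ are transversal to $\iota$, and they stay in $\pp\Omega$ if $z\in\pp\Sigma$. They need not be orthogonal to $\iota$. We fix $E$ in Section \ref{S3}. The area of a graph is
$$
\int_\Sigma (L_0+L_1+L_2),\qquad L_2=B(z,P)[P,P],\quad P=(h,\nabla h),
$$
where $L_0$ does not depend on $P$, $L_1$ is linear in $P$, and $B$ is a smooth family of quadratic forms. By (I),
\begin{equation}\label{null}
\int_\Sigma(L_0+L_1)=\Area(\Sigma)\quad\hbox{for every }h .
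\end{equation}
The second variation is $J(h,h)=2\int_\Sigma B(z,0)[P,P]$. Its integrand is at least $c|\nabla h|^2-Ch^2$, and by (II) it has no kernel in $H^1(\Sigma)$. Set
$$
|h|_1=\|h\|_{L^1(\Sigma)}+\|h\|_{L^1(\pp\Sigma)}+\|h\|_{L^1(\iota^{-1}\Gamma)} .
$$
The spectral projections of $J$ are uniformly bounded on $H^1$, and traces are compact. Hence for each $\delta>0$ there is a space $\mathcal V_\delta$, spanned by finitely many smooth eigenfunctions, whose spectral projection $\Pi$ satisfies
\begin{equation}\label{proj}
|h-\Pi h|_1\leq\delta\|h\|_{H^1},\qquad J(k,h)=J(k,\Pi h)\quad(k\in\mathcal V_\delta).
\end{equation}
The form $J$ is nondegenerate on $\mathcal V_\delta$.

\subsection{Examples}
Any two separating, nondegenerate, embedded free boundary minimal surfaces that meet transversally satisfy our assumptions. Consider the ellipsoid $\{\sum x_i^2/a_i^2\leq1\}$. The Jacobi problem of the disc $\{x_1=0\}$ is
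$$
\Delta h=0,\qquad \pp_nh=a_1^{-2}\big(x_2^2/a_2^4+x_3^2/a_3^4\big)^{-1/2}h .
$$
For fixed $a_2,a_3$ it has a nonzero solution for only countably many $a_1$. So for almost every ellipsoid, Theorems \ref{T1} and \ref{T2} apply to $M=\{x_1x_2=0\}$, whose double curve ends on the boundary.

\section{Geometrical computations}\label{S3}

\subsection{Scherk's surfaces}
Let $\theta$ range over a compact interval of $(0,\pi)$ containing $\pi/2$ and all crossing angles of $M$. On $\R^3$, with coordinates $(x_1,x_2,t)$ and basis $e_1,e_2,e_3$, consider the flat metric
$$
g_\theta=dx_1^2+dx_2^2+2\cos\theta\,dx_1dx_2+dt^2 .
$$
In these coordinates Scherk's minimal surface of angle $\theta$ is $\cS_\theta=\{F_\theta=0\}$, where
$$
F_\theta=\sinh x_1\sinh x_2+\cos\theta\,\cosh x_1\cosh x_2-\cos t .
$$
Write $\nu$ for its unit normal, $\nu_i=\la e_i,\nu\ra$ and $r=\max(|x_1|,|x_2|)$. The following facts are classical; see \cite{K1,MR}.

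\begin{itemize}
\item $\cS_\theta$ is invariant under $x\mapsto-x$, the exchange of $x_1$ and $x_2$, and the reflections in the planes $t\in\pi\Z$. These planes cut it into \emph{cells}. The sections by these planes, which we call \emph{seams}, are geodesics and lines of curvature, with conormal $\pm e_3$.
\item For a large fixed $R_0$, the part $r\geq R_0$ consists of four \emph{wings}. Those along the $x_1$-axis are graphs $x_2=f(\theta,x_1,t)$, with $f=\mp\operatorname{artanh}(\cos\theta)+O(e^{-r})$. This expansion can be differentiated in all variables.
\item The Gauss map has no critical points. It sends the interior of a cell conformally onto one of the hemispheres $\pm\nu_3>0$.
\end{itemize}

Choose a smooth vector field $N_\theta$ along $\cS_\theta$ with $dF_\theta(N_\theta)>0$, invariant under the symmetries above, and equal to $\operatorname{sgn}(x_1)e_2$ where $|x_1|\geq R_0$. The flow in $\theta$ of $-\pp_\theta F_\theta\,N_\theta/dF_\theta(N_\theta)$ gives equivariant diffeomorphisms $Z_\theta$ from $\cS:=\cS_{\pi/2}$ onto $\cS_\theta$. They preserve the seams, and the coordinates $(r,t)$ on the wings. We use them to regard all objects on $\cS_\theta$ as defined on $\cS$.

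Let $\cC$ be a cell, with lower and upper seams $\gamma^-$ and $\gamma^+$, and let $\cC^R=\cC\cap\{r\leq R\}$. Put
$$
\tau(\theta)=\int_\cC\nu_3^2>0,\qquad Q(u,u)=\int_{\cC^R}|\nabla u|^2-|\nabla\nu|^2u^2 .
$$
On the seams put $\lambda=\la\nabla_{e_3}\nu,e_3\ra\neq0$. For a map $X:\cC^R\to\R^3$ whose third component is constant on each seam, define the renormalized area
$$
\cR(X)=\Area(X)-\sum_{e}\int_{\{r=R\}}\la X,e\ra\,dX_3 .
$$
The sum runs over the four wings, $e\in\{\pm e_1,\pm e_2\}$ is the direction of the wing, and the curves are oriented by $t$.

\begin{lemma}\label{Lcell}
At the inclusion, $\cR=-\tau(\theta)+o(1)$ and $D\cR[te_3]=-2\tau(\theta)+o(1)$ as $R\to\infty$. Let $Y$ be a vector field whose third component equals a constant $\vp^\pm$ on $\gamma^\pm$. For any $b\in\R$ and $u=\la Y-be_3,\nu\ra$,
$$
D^2\cR[Y,Y]=Q(u,u)-2(\vp^+-b)\int_{\gamma^+}\lambda u+2(\vp^--b)\int_{\gamma^-}\lambda u+O(e^{-R})\|Y-be_3\|_{H^1(\cC^R)}^2 .
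$$
\end{lemma}

\begin{proof}
The fields $(x,0)$ and $te_3$ have tangential divergences $1+\nu_3^2$ and $1-\nu_3^2$. The divergence theorem for the first one gives $\Area(\cC^R)+\tau=\sum_e\int\la x,e\ra dt+o(1)$. Both limits follow.

Since $\cR$ is invariant under vertical translations, we may take $b=0$. Write $Y=T+u\nu$ with $T$ tangent, and let $S=\nabla\nu$ and $D$ be the shape operator and the connection. The integrand of the second variation of area is
$$
|\nabla u-ST|^2+(\dv T)^2-\operatorname{tr}\big((DT+uS)^2\big).
$$
By the Gauss and Codazzi equations it equals
$$
|\nabla u|^2-|S|^2u^2+\dv\big(T\dv T-D_TT-2uST\big).
$$
Along a geodesic with unit tangent $\sigma$ and conormal $\eta$, the last field has conormal component
$$
T_\eta\pp_\sigma T_\sigma-T_\sigma\pp_\sigma T_\eta-2u\la ST,\eta\ra .
$$
On $\gamma^\pm$ this is $\pm\vp^\pm(\pp_\sigma T_\sigma-2\lambda u)$. On $r=R$ it is $\la Y,e\ra\pp_tY_3-Y_3\pp_t\la Y,e\ra$, up to terms with coefficients $O(e^{-R})$ that contain only derivatives along the curve. Integrate the second of these two terms by parts. The corner contributions cancel those of $\pm\vp^\pm\pp_\sigma T_\sigma$. What remains on $r=R$ is $2\int\la Y,e\ra dY_3$, which is the second derivative of the term subtracted in $\cR$.
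\end{proof}

\begin{lemma}\label{Lhemi}
Let $R$ be large. Each $u\in H^1(\cC^R)$ can be written uniquely as $\la V,\nu\ra+u^\perp$, with $V\in\R^3$ and $u^\perp$ orthogonal to $1,\nu_1,\nu_2$ for the weight $|\nabla\nu|^2$. Moreover
$$
Q(u^\perp,u^\perp)\geq c\int_{\cC^R}|\nabla u^\perp|^2+e^{-r}|u^\perp|^2,\qquad
|Q(\nu_i,u)|\leq Ce^{-R}\|u\|_{H^1}\quad(i=1,2).
$$
\end{lemma}

\begin{proof}
On a hemisphere the pairing of $(\nu_3,\nu_1,\nu_2)$ with $(1,\nu_1,\nu_2)$ is nondegenerate, which gives the decomposition. The Neumann eigenvalues of the hemisphere are $0,2,2,6,\dots$, and the first three eigenfunctions are $1,\nu_1,\nu_2$. So for $R=\infty$ we have $\int|\nabla u^\perp|^2\geq3\int|\nabla\nu|^2|u^\perp|^2$.

For large finite $R$ the same holds with $2$ in place of $3$, by compactness. Indeed, a bound on the Dirichlet integral lets $\int u^2dt$ grow at most linearly in $r$, while the weight decays exponentially. The same remark gives the term with weight $e^{-r}$.

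Finally, $\nu_1$ and $\nu_2$ are Jacobi fields that are even across the seams. Hence $Q(\nu_i,u)$ reduces to an integral over $r=R$.
\end{proof}

\subsection{Coordinates along a double curve}
Fix a component of $\Gamma$, and let $\theta$ be the opening angle of $S^+$ along it. Parametrize it by $s\in[0,1]$ in such a way that the speed $\ell(s)$ satisfies
\begin{equation}\label{balance}
\tau(\theta(s))\,\ell(s)^2=\hbox{constant}.
\end{equation}
The handles will have size proportional to $\ell$, and \eqref{balance} is the balance of forces along the curve. That the size of the handles has to be adjusted along the curve is already part of Kapouleas's program \cite{K2,K3}.

Extend $s$ to a neighbourhood so that $ds$ vanishes on the normal planes of $\Gamma$, and so that $s$ is locally constant on $\pp\Omega$. Let $x_1,x_2$ be the signed distances to the two sheets, divided by $\ell\sin\theta$. We obtain coordinates on a set $\{|x_i|<2\rho\}$ in which
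$$
M=\{x_1x_2=0\},\qquad S^+=\{x_1x_2>0\},\qquad g=\ell(s)^2g_{\theta(s)}+O(|x|).
$$
For a closed curve, $(x,s)$ is identified with $(Ox,s+1)$, where $\pm O$ is the identity or the exchange of $x_1$ and $x_2$. All our constructions are equivariant under these maps. We choose $E$ so that in these charts $E((x_1,0,s),h)=(x_1,h,s)$ and $E((0,x_2,s),h)=(h,x_2,s)$.

\section{The approximation}\label{S4}

Put $\ve=1/(2\pi m)$ and dilate $\Omega$ by $1/\ve$. The dilated coordinates are $(x,t)$, with $0\leq t\leq2\pi m$. From now on constants do not depend on $m$. We write formulas for the wings along the $x_1$-axis; the others are symmetric.

\subsection{The ansatz}
The parameter surface is obtained from $\ve^{-1}\Sigma$ by removing the strips $r<R_0$ and inserting $\cS\cap\{r\leq R_0\}$ along each double curve. This inserts $2m$ cells $\cC_j$, where $\cC_j$ lies between the seams $\gamma_j$ and $\gamma_{j+1}$. It lowers the Euler characteristic by $2m$.

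Along a closed curve we use instead the translate of $\cS$ by $pe_3$, where $p\in\R/2\pi\Z$ is a parameter. If there are $d$ closed curves, these parameters form a torus $\mathbb T^d$. All estimates are uniform on it.

The unknown is $\xi=(A,\psi,h)$, defined as follows.
\begin{itemize}
\item $A_j=(a_j,c_j)\in\R^2\times\R$ is a translation of the cell $\cC_j$. On closed curves we require $\sum_jc_j=0$. At the ends of an arc we set $A_{-1}=(a_0,0)$ and $A_{2m}=(a_{2m-1},0)$. Fixed smooth step functions interpolate these values to a function $A(t)=(a(t),\vp(t))$. It equals $A_j$ on the middle half of $\cC_j$, and $\vp=0$ at the ends of an arc. We write $a=(a^1,a^2)$.
\item $\psi$ is a function on the \emph{core} $\{r\leq R_0+2\}$. There we put $Y=A(t)+\psi N_{\theta(\ve t)}$.
\item $h$ is a section over $\ve^{-1}\Sigma\setminus\{r<R_0\}$. On the wings we put $Y=(a^1,h,\vp)$. The two definitions of $Y$ must agree where both apply.
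\end{itemize}
Let $Y^0=Y-\vp e_3$ and $s=\ve(t+\vp(t))$. Let $\chi$ be a cutoff function of $\ve r$, equal to $1$ for $\ve r\leq\rho/2$ and to $0$ for $\ve r\geq\rho$. Define
\begin{equation}\label{ansatz}
X_\xi=
\begin{cases}
Z_{\theta(s)}+Y&\hbox{on the core},\\
\big(x_1+\chi a^1,\ \chi f(\theta(s),x_1,t)+h,\ t+\chi\vp\big)&\hbox{on the wings},
\end{cases}
\end{equation}
and let $X_\xi$ be the graph of $h$ outside the charts. It maps the boundary into $\pp\Omega$.

These $\xi$ form a linear space $\cY$. To remove the redundancy between $A$ and $\psi$, note that near $x=0$ each cell of $\cS$ is a graph over the $x$-plane. Let $\cX\subset\cY$ be defined by the conditions
\begin{equation}\label{gauge}
\int_{\cC_j}\psi\,\omega(x)\,(1,x_1,x_2)\,dx=0\quad\hbox{for all }j,
\end{equation}
where $\omega$ is a fixed radial bump function. Since the Gauss map is a local diffeomorphism, the value and gradient of $\la V,\nu\ra/\la N_\theta,\nu\ra$ at a point determine $V\in\R^3$. We take the support of $\omega$ so small that
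\begin{equation}\label{moments}
\hbox{the three moments \eqref{gauge} of }\ \la V,\nu\ra/\la N_\theta,\nu\ra\ \hbox{ determine $V$, uniformly in $\theta$.}
\end{equation}

Put $\mathbf a_j=|A_{j+1}-A_j|+|A_j-A_{j-1}|+\ve|A_j|$ and $\mathbf Dh=(\ve h,\nabla h)$. Our norms are
\begin{align*}
\|\xi\|^2&=\sum\mathbf a_j^2+\|\psi\|_{H^1}^2+\|\mathbf Dh\|_{L^2}^2,\\
\|\xi\|_*^2&=\sum\mathbf a_j^2+\|\psi\|_{H^3}^2+\|\mathbf Dh\|_{H^2}^2 .
\end{align*}
We also use the local size $[\xi]\leq\|\xi\|_*$. It is the supremum of the norms $\|\xi\|_*$ computed on a single cell, with its wings up to $r=\rho/\ve$, or on a single unit ball.

If $A=0$, then $\psi$ and $h$ join to form one function on the parameter surface, again called $\psi$. For a functional $\Phi$ on $\cY$ which acts on such elements by $\int\Phi_0\psi+\int_\pp\Phi_1\psi$, we put
$$
\|\Phi\|_{**}=\sup_{\|\xi\|\leq1}|\Phi(\xi)|+\|\Phi_0\|_{H^1}+\|\Phi_1\|_{H^{3/2}} .
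$$
We call $\Phi_0$ and $\Phi_1$ the densities of $\Phi$.

Let $\zeta(r)$ be a cutoff equal to $0$ for $r\leq R_0$ and to $1$ for $r\geq R_0+1$. Then $\tilde h=\zeta h+(1-\zeta)a^2$ is defined on all of $\ve^{-1}\Sigma$. Rescaling only the independent variable, we also regard it as a section over $\Sigma$. The scale invariance of the Dirichlet integral and the trace theorem give
\begin{equation}\label{trace}
\|\tilde h\|_{H^1(\Sigma)}\leq C\|\xi\|,\qquad \int_{\{r\leq R\}}|Y^0|^2\leq \frac{CR}{\ve}\|\xi\|^2\quad(1\leq R\leq\rho/\ve).
\end{equation}

\subsection{The area functional}
On a wing, $X_\xi$ is the graph of $H=\chi f+h$, transported by the diffeomorphism $(x_1,t)\mapsto(x_1+\chi a^1,t+\chi\vp)$ of $\ve^{-1}\Sigma$. Extend $H$ across the strips as $\zeta\chi f+\tilde h$, and subtract the identity \eqref{null} for the transported function. This gives
\begin{equation}\label{split}
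\cA(\xi):=\Area(X_\xi)-\ve^{-2}\Area(\Sigma)=\int_{\mathcal D}F+\int_{\mathcal W}G .
\end{equation}
Here $\mathcal D$ is the disjoint union of the parts $r\leq R_0+1$ of the Scherk pieces and of $\ve^{-1}\Sigma$, and $\mathcal W$ is the rest of $\ve^{-1}\Sigma$. On the strips, $Y$ means $(a^1,\tilde h,\vp)$.

The integrand $F$ is a smooth function of the point $y\in\mathcal D$ and of $(\ve,s,\ve Y^0,\vp',\nabla Y^0)$, periodic in $y$ along the curve.

The integrand $G$ is $L_2$ after a change of variables, so it vanishes to second order in $\mathbf DH$. Let $\kappa=e^{-r}+\ve$ in the charts, and $\kappa=0$ outside. The vector $\mathbf D(\chi f)$ is a smooth function of $(\ve\vp,\vp')$ which is $O(\kappa)$ together with all its derivatives. Thus $G$ is a smooth function of $y$, $\mathbf A=(\ve A,A')$ and $\mathbf Dh$, and
\begin{equation}\label{G}
\big|\pp_{y,\mathbf A}^{\,i}\,\pp_{\mathbf Dh}^{\,l}G\big|\leq C_{i,l}\,(\kappa+|\mathbf Dh|)^{\max(2-l,0)} .
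\end{equation}
At $\xi=0$ we have $\pp^2_{\mathbf Dh}G=2B(\ve y,0)+O(\kappa)$. The integrals of $\kappa$ and $\kappa^2$ over the wings of one cell are bounded. We set $\cL=D^2\cA(0)$.

\begin{lemma}\label{Lsmooth}
We have $|\cL(\xi,\hat\xi)|\leq C\|\xi\|\|\hat\xi\|$. If $[\xi]$ is smaller than a fixed constant, then $X_\xi$ is an embedding, and
$$
\big\|(D^2\cA(\xi)-\cL)(\hat\xi,\cdot)\big\|_{**}\leq C[\xi]\,\|\hat\xi\|_* .
$$
\end{lemma}

\begin{proof}
Distances along $X_0$ are uniformly comparable to ambient distances. In coordinates, $X_\xi-X_0$ has gradient $O([\xi])$ and size $O([\xi]/\ve)$. Hence $X_\xi$ is an embedding.

Work on one cell with its wings. By \eqref{G}, each term in a derivative of $G$ contains at least two factors of the type $\kappa$ or $\mathbf Dh$. Estimate two of them in $L^2$, including the test field if it occurs in this form. Estimate all other factors, among them every $\mathbf A$, in $L^\infty$. The terms from $F$ are handled in the same way, since their domain has bounded area. Thus the second derivative is bounded by the product of the local norms $\|\cdot\|$ of its arguments. The third derivative in the direction $\xi$ is bounded by $C[\xi]$ times that product. Summing over cells and over unit balls outside the charts gives the bounds in the dual norm.

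The densities are the Euler--Lagrange expression and the conormal derivative. They are controlled by the $H^2$ norm of $\pp_{\mathbf Dh}G$ and of the corresponding derivatives of $F$. The same count applies to them, because $H^2$ is an algebra on unit balls.
\end{proof}

Let $\Lambda(s,y,\nabla Y)$ be the \emph{frozen} integrand: the integrand of \eqref{split} when $s$ is held constant, $\chi=1$, and the metric is $\ell(s)^2g_{\theta(s)}$. In this case $L_0+L_1$ is the pullback of the closed form $\ell^2\,d\la x,e_1\ra\wedge dt$. By Stokes' theorem,
\begin{equation}\label{frozen}
\hbox{the integral of $\Lambda$ over the part $r\leq R$ of a cell is }\ \ell^2\,\cR(Z_\theta+Y).
\end{equation}
Lemma \ref{Lcell} and \eqref{balance} now give two facts.
\begin{itemize}
\item[(F1)] The integral of $\Lambda(s,y,0)$ over a whole cell does not depend on $s$.
\item[(F2)] The first variation of $\Lambda$ at $Y=0$ is an exact form $d\Theta_s(Y)$. The form $\Theta_s(Y)$ is linear in the value of $Y$. It and its $s$-derivatives are $O(e^{-r}|Y|)$. The integral of $\Theta_s(e_3)$ over a level set of $t$ is $-2\tau\ell^2/\pi$, independently of the level and of $s$.
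\end{itemize}
In (F2), $\Theta_s(Y)$ is the conormal flux of $Y$ on Scherk's surface minus the contraction of $Y$ with the closed forms above.

\subsection{The size of the error}

\begin{lemma}\label{Lerror}
We have $|D\cA(0)[\xi]|\leq C\ve^{1/2}\|\xi\|+C|\tilde h|_1$. The densities of $D\cA(0)$ have norm $O(\ve^{1/2})$.
\end{lemma}

\begin{proof}
The frozen surface is minimal and orthogonal to the planes of its seams. The true metric differs from the frozen one by $O(\ve(1+r))$. On the wings, $\mathbf D(\chi f)$ differs from its frozen value by $O(\ve)$, with derivatives $O(\ve e^{-r}+\ve^2)$. Therefore the mean curvature of $X_0$ is $O(\ve e^{-r/2}+\ve^2)$, and its contact angle is $\pi/2+O(\ve)$. The same bounds hold for their derivatives. This proves the claim on the densities.

Suppose that $\vp=0$. The normal velocity is $O(|a|+|\psi|)$ on the core and $O(|h|+\kappa|a|)$ elsewhere. The function $a$ is the trace of $\tilde h$ on $r=0$, and
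$$
\ve\int e^{-r/2}|Y^0|\leq C\ve\int|a|\,dt+C\ve^{1/2}\|\xi\| .
$$
The first variation formula gives the estimate in this case.

It remains to consider $Y=\vp e_3$. The derivatives of the true and frozen integrands with respect to $(\ve\vp,\vp')$ differ by $O(\ve e^{-r/2}+\ve^2)$. Hence
$$
D\cA(0)[\xi]=\int\Big(\ve\vp\,\pp_s\Lambda+d\vp\wedge\Theta_s(e_3)\Big)\Big|_{s=\ve t}+O(\ve)\sum\mathbf a_j .
$$
By (F2) the second term integrates to a constant times $\int\vp'\,dt=0$. In the first, replace $s$ and $\vp$ by constants on each cell. The result is zero by (F1), and the error is again $O(\ve)\sum\mathbf a_j$. Finally, $\sum\mathbf a_j\leq C\ve^{-1/2}\|\xi\|$.
\end{proof}

\subsection{The global correction}
The term $|\tilde h|_1$ is not small, and we remove it by moving the sheets. Given a smooth section $k$ over $\Sigma$, define $\xi_k\in\cX$ as follows. Take $c_j=0$, and let $a_j$ consist of the values of $k$ on the two sheets at the centre of $\cC_j$. Put $\psi=0$ for $r\leq R_0$, and $h=\zeta k(\ve\,\cdot)+(1-\zeta)a^2$.

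Then $\mathbf A$, $\psi$ and $\mathbf Dh$ are $O(\ve)$ with their derivatives, and $\nabla\mathbf Dh=O(\ve^2)$ on $\mathcal W$. From \eqref{G} and $\int\kappa^2\leq C/\ve$ we get
\begin{equation}\label{lift}
\|\xi_k\|_*\leq C_k,\qquad[\xi_k]\leq C_k\ve^{1/2},\qquad
|\cL(\xi_k,\xi)-J(k,\tilde h)|\leq C_k\ve^{1/2}\|\xi\| .
\end{equation}
The densities of $\cL(\xi_k,\cdot)$ are $O(\ve\kappa+\ve^2)$ in the interior and $O(\ve)$ on the boundary, so their norms are at most $C_k\ve^{1/2}$. Here $C_k$ depends only on $\|k\|_{C^4}$.

\begin{lemma}\label{Lapprox}
Given $\delta>0$, let $k\in\mathcal V_\delta$ solve $J(k,\hat k)=-D\cA(0)[\xi_{\hat k}]$ for all $\hat k\in\mathcal V_\delta$. Then $\|k\|_{C^4}\leq C_\delta$ and
$$
\|D\cA(\xi_k)\|_{**}\leq C\delta+C_\delta\ve^{1/2},
$$
with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
The bound on $k$ follows from Lemma \ref{Lerror}. Given $\xi$, put $\hat k=\Pi\tilde h$. By \eqref{proj} and Lemma \ref{Lerror},
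$$
|D\cA(0)[\xi]+J(k,\tilde h)|=|D\cA(0)[\xi-\xi_{\hat k}]|\leq(C\delta+C_\delta\ve^{1/2})\|\xi\| .
$$
By Lemma \ref{Lsmooth}, $D\cA(\xi_k)$ differs from $D\cA(0)+\cL(\xi_k,\cdot)$ by at most $C[\xi_k]\|\xi_k\|_*$. Now use \eqref{lift} and the bounds on the densities.
\end{proof}

\section{The proofs of the theorems}\label{S5}

We use two propositions. The first is proved in Section \ref{S6}.

\begin{prop}\label{Plinear}
Let $m$ be large and $\|\Phi\|_{**}<\infty$. There is a unique $\xi\in\cX$ with $\cL(\xi,\cdot)=\Phi$ on $\cX$, and $\|\xi\|_*\leq C\|\Phi\|_{**}$.
\end{prop}

The second, proved in Section \ref{S7}, is a version with parameters of the construction in \cite{PR,AdPW}.

\begin{prop}\label{Player}
Let $S_p\subset\Omega$, $p\in\mathbb T^d$, be a smooth family of properly embedded surfaces orthogonal to $\pp\Omega$, each separating $\Omega$ into a positive and a negative side. Let $V_j$ be the normal velocity of $\pp/\pp p_j$. Assume that there are smooth functions $K_1,\dots,K_d$ on $S_p$, depending smoothly on $p$, such that:
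\begin{itemize}
\item[(a)] the mean curvature of $S_p$ is a linear combination of the $K_i$;
\item[(b)] $\int K_iV_j=\delta_{ij}$;
\item[(c)] at each maximum point of $\Area(S_p)$, the second variation of area is nondegenerate on $\{h:\int K_ih=0\hbox{ for all }i\}$.
\end{itemize}
Then for all small $\alpha$ there are $p_\alpha$ and a solution $u_\alpha$ of \eqref{AC} such that $u_\alpha-w(d_\alpha/\alpha)\to0$ uniformly and $\mu_\alpha-\sigma_0\mathcal H^2|_{S_{p_\alpha}}\rightharpoonup0$. Here $d_\alpha$ is the signed distance to $S_{p_\alpha}$.
\end{prop}

\subsection{The nonlinear problem}
Fix a small $\delta$, take $k$ from Lemma \ref{Lapprox}, and let $m$ be large. Denote by $\cL^{-1}$ the operator of Proposition \ref{Plinear}. By Lemma \ref{Lsmooth} and \eqref{lift}, the map
$$
\eta\mapsto\eta-\cL^{-1}D\cA(\xi_k+\eta)
$$
has Lipschitz constant at most $1/2$ on a ball $\|\eta\|_*\leq c$ of $\cX$, with $c$ independent of $\delta$. By Lemma \ref{Lapprox} it moves the origin by at most $C\delta+C_\delta\ve^{1/2}$. So it has a unique fixed point in that ball.

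Letting $\delta\to0$ slowly as $m\to\infty$, we obtain $\xi(p)\in\cX$ such that
\begin{equation}\label{sol}
D\cA(\xi(p))=0\ \hbox{ on }\cX,\qquad \sup_p\,[\xi(p)]\to0,
\end{equation}
and $D^2\cA(\xi(p))$ has no kernel in $\cX$.

To compare nearby values of $p$, identify the parameter surfaces by a diffeomorphism that translates the core along $e_3$ and is the identity for $r\geq R_0+3$. This identifies the spaces $\cX$. By the implicit function theorem, $\xi(p)$ is smooth in $p$. By uniqueness it is well defined on $\mathbb T^d$.

Let $S_p\subset\Omega$ be the image of $X_{\xi(p)}$ in the original scale. It is embedded. It separates $\Omega$, because it is isotopic through embeddings to the image of $X_0$. By \eqref{sol}, $S_p$ converges to $M$ in $C^1$ away from $\Gamma$, and its area within distance $\varrho$ of $\Gamma$ is at most $C\varrho+o(1)$. Thus $S_p\to M$ as varifolds and in Hausdorff distance, and its two sides converge to $S^\pm$. All this is uniform in $p$.

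\subsection{Adjusting the phases: proof of Theorem \ref{T2}}
By \eqref{sol}, the first variation of $S_p$ along variations with $A=0$ is a combination of the moments \eqref{gauge}. Hence $S_p$ meets $\pp\Omega$ orthogonally and is smooth, by elliptic regularity.

Let $T(\hat\xi,\hat p)$ be the normal velocity produced by a variation $(\hat\xi,\hat p)\in\cX\times\R^d$. We claim that $T$ is an isomorphism onto $H^1(S_p)$. On the support of $\omega$ in $\cC_j$ the variation field is
$$
\hat A_j+\hat pe_3+\hat\psi N+O(\ve)(|\hat A_j|+|\hat p|),
$$
where $\hat p$ stands for the entry belonging to that curve, or for $0$ on an arc. Divide its normal component by that of $N$, and take the moments \eqref{gauge}. The term $\hat\psi$ drops out. Since $\sum\hat c_j=0$ on closed curves, $(\hat A,\hat p)\mapsto(\hat A_j+\hat pe_3)_j$ is a bijection onto all sequences, with bounded inverse in the maximum norm. By \eqref{moments} and \eqref{sol}, any prescribed moments therefore come from exactly one $(\hat A,\hat p)$. The normal velocity then determines $\hat\psi$ and $\hat h$. This proves the claim.

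The argument also shows that $\hat p_i$ is a combination of moments of $T(\hat\xi,\hat p)$. So $\hat p_i=\int K_i\,T(\hat\xi,\hat p)$ for smooth functions $K_i$, and $T(\cX\times0)$ is their orthogonal complement. Now \eqref{sol} gives condition (a) of Proposition \ref{Player}. Condition (b) holds because $V_j=T(\pp_j\xi,\pp_jp)$.

At a maximum point of $\Area(S_p)$, conditions (a) and (b) force the mean curvature to vanish. We take this surface as $M_m$. Its convergence away from $\Gamma$ is smooth by elliptic regularity. This proves Theorem \ref{T2}. \qed

\subsection{Proof of Theorem \ref{T1}}
At a maximum point $S_p$ is stationary. Hence $D^2\cA(\xi(p))$ is the second variation of area composed with $T$, and condition (c) holds as well.

Apply Proposition \ref{Player} for each large $m$, and let $m=m(\alpha)$ tend to infinity slowly enough. This gives both convergence statements. By elliptic estimates, $u_\alpha$ is $C^1$-close to $w(d_\alpha/\alpha)$ at scale $\alpha$. So its zero set is diffeomorphic to $S_{p_\alpha}$, whose Euler characteristic is $\chi(\Sigma)-2mq$. \qed

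\subsection{Proof of Theorem \ref{T3}}
We use the following known results.
\begin{itemize}
\item For a generic metric, every closed embedded minimal surface is nondegenerate \cite{W1}, and any two distinct connected ones are transversal \cite{W2}.
\item For a generic metric, there is a sequence of closed connected embedded minimal surfaces $\Sigma_j$ such that the normalized measures of $\Sigma_1+\dots+\Sigma_l$ converge to the normalized volume as $l\to\infty$ \cite{MNS}.
\item If the Ricci curvature is positive, any two closed minimal surfaces meet \cite{Fr}. In particular, embedded ones are connected.
\end{itemize}
Since $H_2(\Omega;\Z_2)=0$, closed embedded surfaces separate. So the union of two distinct closed embedded minimal surfaces satisfies all hypotheses of Theorem \ref{T2}.

Let $\mathcal M$ be the set of these surfaces, regarded as varifolds. Let $\overline{\mathcal M}$ be its closure and $\mathcal M'$ the closed set of its accumulation points. By Theorem \ref{T2}, the sum of two distinct elements of $\mathcal M$ lies in $\mathcal M'$. If $U\in\mathcal M'$ and $\hat U\in\overline{\mathcal M}$, we can approximate them by distinct elements of $\mathcal M$. Hence $U+\hat U\in\mathcal M'$. Starting from $\Sigma_1+\Sigma_2$, induction gives $\sum n_i\Sigma_i\in\mathcal M'$.

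By Proposition \ref{Player} with $d=0$, each element of $\mathcal M$ is the limit interface of solutions defined for all small $\alpha$. A diagonal argument extends this to $\overline{\mathcal M}$. This proves (a).

For (b), apply (a) to the sums $\Sigma_1+\dots+\Sigma_l$, which involve two distinct surfaces when $l$ is large, and let $l\to\infty$. For the last assertion use the sums $l\Sigma+\hat\Sigma$, where $\Sigma$ is the given surface and $\hat\Sigma\neq\Sigma$ is any other element of $\mathcal M$. \qed

\section{The projected linear problem}\label{S6}

In this section $R=\ve^{-1/2}$. On the cell $\cC_j$ we freeze $s$ at the centre. We write $\ell_j$, $\nu^j$ and $Q_j$ for the resulting speed, normal and form on $\cC_j^R$. For a seam $\gamma_j$ we put
$$
m_j(\xi)=\ell^2\int_{\gamma_j\cap\{r\leq R\}}\lambda\,\la Y^0,\nu\ra ,
$$
with $s$ frozen at that seam. Finally, $J_R$ is the part of the integral $J$ outside $\{r\leq R\}$.

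\subsection{The structure of the Hessian}

\begin{lemma}\label{Lstructure}
Let $\|\xi\|,\|\hat\xi\|\leq C$. Let $b_j,\hat b_j$ be real numbers with $\sum|b_j-c_j|^2+\sum|\hat b_j-\hat c_j|^2\leq C$. On an arc, set them equal to $0$ for $j=-1$ and $j=2m$. Put $u_j=\la Y-b_je_3,\nu^j\ra$, and define $\hat u_j$ in the same way. Then, as $\ve\to0$,
\begin{equation}\label{structure}
\begin{split}
\cL(\xi,\hat\xi)={}&\sum\ell_j^2\,Q_j(u_j,\hat u_j)+J_R(h,\hat h)\\
&-\sum\Big[(b_j-b_{j-1})\,m_j(\hat\xi)+(\hat b_j-\hat b_{j-1})\,m_j(\xi)\Big]+o(1).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The integral of $\kappa^2$ over the part $r\geq R$ of the wings of a cell is $O(\ve)$. By \eqref{G}, the region outside $\{r\leq R\}$ contributes $J_R(h,\hat h)+O(\ve^{1/2})$.

For $r\leq R$, the terms that contain $\ve Y^0$ or $\ve\hat Y^0$ contribute $O((\ve R)^{1/2})$, by \eqref{G} and \eqref{trace}. In the other terms we may replace the integrand by $\Lambda(\ve(t+\vp),y,\nabla Y)$, with an error $O(\ve R)$.

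The second derivative of this integrand contains terms with $\ve\vp$. They need care, because $\ve\vp$ can be as large as $\vp'$. They are
$$
I_1=\ve^2\int\vp\hat\vp\,\pp_s^2\Lambda,\qquad I_2=\ve\int\vp\;d\big(\pp_s\Theta_s(\hat Y)\big),
$$
and the term symmetric to $I_2$. In both, $s=\ve t$ is substituted after differentiation.

In $I_1$ replace $s$ and $\vp\hat\vp$ by constants on each cell. By (F1), $|I_1|\leq C\ve\sum\mathbf a_j\hat{\mathbf a}_j+o(1)$. In $I_2$ the part $\hat\vp e_3$ of $\hat Y$ contributes only an exponentially small truncation error, by (F2). For the part $\hat Y^0$ we integrate by parts, recalling that $\vp=0$ at the ends of an arc. By \eqref{trace},
$$
|I_2|\leq C\ve\int(|\vp'|+\ve|\vp|)\,e^{-r}|\hat Y^0|+o(1)=o(1).
$$

In the remaining term we freeze $s$ on each cell, with error $O(\ve)$. By \eqref{frozen} it becomes $\sum\ell_j^2D^2\cR[Y,\hat Y]$. The third component of $Y$ is constant on each seam, since $N$ is tangent to the plane of the seam. So we can apply Lemma \ref{Lcell}, with $b=b_j$ on $\cC_j$.

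Let $\vp_j$ be the value of $\vp$ on $\gamma_j$. In the quadratic form, the two cells adjacent to $\gamma_j$ contribute
$$
-2(\vp_j-b_{j-1})\,m_j+2(\vp_j-b_j)\,m_j=-2(b_j-b_{j-1})\,m_j .
$$
Their frozen data differ by $O(\ve)$, which causes a total error $O(\ve^{1/2})$ by \eqref{trace}. At the ends of an arc the same expression results, because $\vp_j=0$ there. The bilinear version of this computation is \eqref{structure}.
\end{proof}

\subsection{Proof of Proposition \ref{Plinear}}
We first prove that, for large $m$,
\begin{equation}\label{infsup}
\|\xi\|\leq C\sup\{\cL(\xi,\hat\xi):\hat\xi\in\cX,\ \|\hat\xi\|\leq1\}\quad\hbox{for all }\xi\in\cX .
\end{equation}
Otherwise there is a sequence $\ve\to0$ and there are $\xi$ with $\|\xi\|=1$ for which the supremum tends to zero.

\emph{Step 1: the sheets.} A subsequence of the $\tilde h$ converges weakly in $H^1(\Sigma)$. Testing with $\xi_k$ and using \eqref{lift}, we see that the limit lies in the kernel of $J$. By (II) it is zero. Thus $\tilde h\to0$ in $L^2(\Sigma)$.

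\emph{Step 2: the coupling term.} Using Lemma \ref{Lhemi}, write
\begin{equation}\label{decomp}
\la Y,\nu^j\ra=\la V_j,\nu^j\ra+u_j^\perp\quad\hbox{on }\cC_j^R,\qquad V_j=(v_j,b_j)\in\R^2\times\R .
\end{equation}
Applying the decomposition to $Y-A_j$ shows that $\sum|V_j-A_j|^2+\sum\|\nabla u_j^\perp\|_{L^2}^2\leq C$. So these $b_j$ are admissible in Lemma \ref{Lstructure}. By the last estimate of Lemma \ref{Lhemi}, we may replace $u_j$ by $u_j^\perp$ in the terms $Q_j$ of \eqref{structure}.

We test with the motion that translates each cell rigidly along the curve. Let $\hat b_j=b_j$ on arcs, and let $\hat b_j$ be $b_j$ minus its mean on closed curves. Take $\hat A_j=(0,\hat b_j)$ and
$$
\hat Y=\hat\vp e_3+\chi\,(\hat b_j-\hat\vp)\,\frac{\nu_3}{\la N,\nu\ra}\,N\quad\hbox{on }\cC_j,
$$
where $\nu$ and $N$ are evaluated at $\theta(\ve t)$. This field is continuous because $\nu_3=0$ on the seams. It satisfies \eqref{gauge} because $\hat\vp=\hat b_j$ in the middle of the cell. Its norm is bounded. The functions $\hat u_j$ and their gradients are $O(\ve e^{-r}\hat{\mathbf a}_j)$, and $m_j(\hat\xi)=0$. Hence \eqref{structure} gives
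\begin{equation}\label{coupling}
\sum(b_j-b_{j-1})\,m_j(\xi)\to0 .
\end{equation}

\emph{Step 3: the positive part.} Take $\hat\xi=\xi$ in \eqref{structure}. By \eqref{coupling}, Lemma \ref{Lhemi} and Step 1,
\begin{equation}\label{positive}
\sum\int_{\cC_j^R}\big(|\nabla u_j^\perp|^2+e^{-r}|u_j^\perp|^2\big)+\int_{\mathcal W\setminus\{r\leq R\}}|\nabla h|^2\to0 .
\end{equation}

\emph{Step 4: the spacing.} Since $\lambda\neq0$, there are uniformly smooth bump functions $\beta_j$, each supported near a point of $\gamma_j$ in $\{r<R_0\}$, with $m_j(\beta_j)=1$. Test with $\hat A=0$, $\hat b=0$ and $\hat\psi=\sum(b_j-b_{j-1})\beta_j$. From \eqref{structure} and \eqref{positive} we get $\sum(b_j-b_{j-1})^2\to0$.

\emph{Step 5: conclusion.} On the part of an interior seam $\gamma_j$ that lies in the core, compare \eqref{decomp} for the two adjacent cells. Since $\nu_3=0$ there,
$$
\la v_j-v_{j-1},\nu^j\ra=u_{j-1}^\perp-u_j^\perp+O(\ve)(|Y^0|+|v_{j-1}|).
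$$
The normals along a seam span the $x$-plane. So \eqref{positive} and \eqref{trace} give $\sum|v_j-v_{j-1}|^2\to0$.

Next divide \eqref{decomp} by $\la N,\nu^j\ra$ and take the moments \eqref{gauge}. By \eqref{moments} and \eqref{positive}, $\sum|A_j-V_j|^2\to0$. Therefore $\sum|A_j-A_{j-1}|^2\to0$. The Poincar\'e inequality for $c_j$ and \eqref{trace} for $a_j$ now give $\sum\mathbf a_j^2\to0$.

Finally, solve $\la Y-V_j,\nu^j\ra=u_j^\perp$ for $\psi$ on the core, and for $h$ on the wings. On the wings $\nu_1$, $\nu_3$ and $\nabla\nu$ are $O(e^{-r})$, while $|\nu_2|\geq c$. Thus \eqref{positive} yields $\|\psi\|_{H^1}+\|\nabla h\|_{L^2}\to0$. Together with Step 1 this says $\|\xi\|\to0$, a contradiction.

Since $\cL$ is bounded and symmetric, \eqref{infsup} gives existence, uniqueness and $\|\xi\|\leq C\|\Phi\|_{**}$.

For the higher derivatives, test with arbitrary $\hat\psi$ and $\hat A=0$. Then $\cL(\xi,\cdot)-\Phi$ is a combination of the moments \eqref{gauge}. Testing with bump functions bounds its coefficients in $\ell^2$ by $C\|\Phi\|_{**}$. So $\psi$ and $h$ solve a uniformly elliptic scalar equation with conormal boundary condition. In this equation $A$ enters only through smooth terms of size $O(\kappa\mathbf a_j)$, and $h$ only through $\mathbf Dh$. Apply the $H^3$ estimate on unit balls to $\psi$, and to $h$ minus its local mean. Summing the squares gives $\|\xi\|_*\leq C\|\Phi\|_{**}$. \qed

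\section{The reduction for the Allen--Cahn equation}\label{S7}

We prove Proposition \ref{Player}. The family $S_p$ is now fixed, and constants may depend on it. Let $H$ denote the mean curvature of $S_p$. It vanishes on the set where $\Area(S_p)$ is maximal. We let $p$ vary in the closure of a small neighbourhood $\mathcal O$ of that set.

\subsection{The ansatz}
Extend the normal of $S_p$ to a unit vector field tangent to $\pp\Omega$, and use its flow to define coordinates $(y,z)$ near $S_p$. Dilate by $1/\alpha$. The inverse metric and the volume density $\mathcal J$ satisfy
$$
g^{zz}=1+O(\alpha^2z^2),\qquad g^{zi}=O(\alpha z),\qquad \mathcal J=1+\alpha Hz+O(\alpha^2z^2).
$$
Each derivative in $y$ gains a factor $\alpha$. We cut off $w$ at $|z|=\alpha^{-1/2}$, so that it equals $\pm1$ beyond. The resulting errors are smaller than any power of $\alpha$, and we omit them.

We look for
$$
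u=w(z-h(y))+v,\qquad\int v\,w'(z)\,dz=0\ \hbox{ for all }y,\qquad\int K_ih=0 .
$$
Let $\|(h,v)\|^2=\int(|\nabla h|^2+\alpha^2h^2)+\|v\|_{H^1}^2$. The norm $\|\cdot\|_*$ also includes the $L^2$ norms of $\nabla^2h$ and $\nabla^2v$. The Sobolev and trace inequalities on the undilated surface give
\begin{equation}\label{sob}
\|h\|_{L^{20}}\leq C\alpha^{-1/10}\|h\|,\quad\|h\|_{L^\infty}\leq C\alpha^{-1/10}\|h\|_*,\quad\|h\|_{L^2(\pp)}\leq C\alpha^{-1/2}\|h\| .
\end{equation}
We identify a test pair $(\hat h,\hat v)$ with the function $\hat v-\hat hw'(z)$. For a functional on such pairs, $\|\cdot\|_{**}$ now denotes the dual norm plus the infimum of $\|\Phi_0\|_{L^2}+\|\Phi_1\|_{H^{1/2}}$ over the interior and boundary densities that represent it.

Using $W(w)=w'^2/2$ and $W'(w)=w''$, we write the energy $\int\frac12|\nabla u|^2+W(u)$ as $\cE=\cE_0+\cE_1+\cE_2$, where
\begin{align*}
\cE_0&=\alpha^{-2}\int_\R w'(\zeta)^2\,\mathcal B\big(\alpha(h+\zeta)\big)\,d\zeta,\\
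\cE_1&=\int w'(z-h)\Big[(g^{zz}-1-g^{zi}h_i)v_z+(g^{zi}-g^{ij}h_j)v_i-v\,\pp_z\log\mathcal J\Big]dV,\\
\cE_2&=\int\Big[\tfrac12|\nabla v|^2+W(u)-W(u-v)-W'(u-v)v\Big]dV .
\end{align*}
Here $\mathcal B(k)$ is the integral of $\frac12(1+|d(z-k)|^2)\mathcal J$ over $z=k(y)$, in the original scale. The area of this graph is the integral of $|d(z-k)|\mathcal J$. So $\mathcal B$ agrees with the area up to terms of fourth order in $(k,\nabla k)$.

\subsection{Solving the projected problem}
\emph{The error.} By (a) the first variation of area vanishes on admissible $\hat h$, and $\int\zeta w'^2=0$. Hence $D\cE_0(0)$ has dual norm $O(\alpha)$. In $\cE_1$ the term $\alpha Hw'v$ vanishes to leading order by orthogonality. The term $w'g^{zi}v_i$ is integrated by parts in $y$. What remains is $O(\alpha^2e^{-|z|})$ in the interior and $O(\alpha e^{-|z|})$ on the boundary. The densities obey the same bounds, since $\alpha Hw'/\mathcal J$ represents the zero functional. Therefore
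$$
\|D\cE(0)\|_{**}\leq C\alpha^{1/2}.
$$

\emph{The Hessian.} In the variable $h$ it is $\sigma_0D^2\mathcal B(0)+O(\alpha)$. By (c) this is uniformly invertible if $\mathcal O$ is small. In the variable $v$ it is coercive in $H^1$, by the spectral gap of $-\pp_z^2+W''(w)$ on the orthogonal complement of $w'$.

The mixed terms come from $\cE_1$. The term $w'g^{ij}h_jv_i$ vanishes to leading order by orthogonality. The term $hw''g^{zi}v_i$ is $O(\alpha^{1/2})$, after integrating by parts in $y$ and using \eqref{sob}. The term $\alpha Hhw''v$ is $O(\sup|H|)$, and the others are $O(\alpha)$. After shrinking $\mathcal O$, the Hessian is thus uniformly invertible in the norm $\|\cdot\|$.

Suppose that $D^2\cE(0)(h,v)=\Phi$. Then $v-hw'$ solves the linearized Neumann problem with data $\Phi_0,\Phi_1$, up to a combination of the functions $K_iw'/\mathcal J$. Testing with $\hat h=K_i$ bounds that combination in $L^2$ by $C\|\Phi\|_{**}$. The function $w'$ solves the homogeneous problem up to $O(\alpha e^{-|z|})$. So over each unit ball of the surface we may subtract from $h$ its mean, and apply the local $H^2$ estimates. Summing, we get $\|(h,v)\|_*\leq C\|\Phi\|_{**}$.

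\emph{The nonlinear terms.} Let $\|(h,v)\|_*\leq\alpha^{1/5}$. By the formulas above, each term of $D^3\cE$ contains at least two factors from the list $\alpha h,\nabla h,v,\nabla v$, at most two of which are gradients. Besides these it contains at most three undifferentiated variations of $h$, and each costs $\alpha^{-1/10}$ by \eqref{sob}. All terms containing a variation of $h$ decay exponentially in $z$.

The densities of $D\cE$ are obtained from $-\Delta u+W'(u)$ and $\pp_nu$ by adding integrals in $z$ of these functions against $w'(z-h)-w'(z)$. In their second derivatives each term contains a factor from the list above or one of $\nabla^2h,\nabla^2v$, and the latter occur linearly. H\"older's inequality, with $H^2\subset L^\infty\cap W^{1,4}$, gives
$$
\|D^3\cE[\eta_1,\eta_2,\cdot]\|_{**}\leq C\alpha^{-3/10}\|\eta_1\|_*\|\eta_2\|_* .
$$

The contraction principle now yields a critical point $(h_p,v_p)$ of $\cE$ with $\|(h_p,v_p)\|_*\leq C\alpha^{1/2}$. It is locally unique and depends smoothly on $p$. By \eqref{sob}, the corresponding function $u_p$ has the two convergence properties stated in Proposition \ref{Player}, uniformly in $p$.

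\subsection{Adjusting the parameter}
The reduced energy $\alpha^2\cE(h_p,v_p)$ converges uniformly to $\sigma_0\Area(S_p)$. For small $\alpha$ it therefore has a maximum at an interior point $p_\alpha\in\mathcal O$. Let $u=u_{p_\alpha}$.

Since $h$ is uniformly small, every $H^1$ function can be written as $\hat v-\hat hw'(z-h)$, with $\hat v$ orthogonal to $w'$ and $\hat h$ unconstrained. The first variation of the energy at $u$ in this direction equals $\sum\lambda_i\int K_i\hat h$ for some numbers $\lambda_i$.

Now vary $p_j$. Transport $(h,v)$ by diffeomorphisms of $\Omega$ that carry the coordinates $(y,z)$ along, and correct $h$ by a combination of the $K_i$ to maintain the constraints. The derivative of the energy is zero, because $(h,v)$ is critical and $p_\alpha$ is a maximum. On the other hand, the $\hat h$-component of $\alpha\,\pp u/\pp p_j$ is $V_j+o(1)$ in $L^2(S_{p_\alpha})$, since $\|(h,v)\|_*\to0$. By (b),
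$$
\sum_i\lambda_i\big(\delta_{ij}+o(1)\big)=0\quad\hbox{for all }j .
$$
Hence all $\lambda_i$ vanish, and $u$ solves \eqref{AC} in the original scale. This proves Proposition \ref{Player}. \qed

\begin{thebibliography}{99}
\bibitem{AdPW} O. Agudelo, M. del Pino, J. Wei, \emph{Catenoidal layers for the Allen--Cahn equation in bounded domains}, arXiv preprint (2015).
\bibitem{Br} F. Brezzi, \emph{On the existence, uniqueness and approximation of saddle-point problems arising from Lagrangian multipliers}, RAIRO 8 (1974).
\bibitem{CS} A. Chu, D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.
\bibitem{DFP} H. Dang, P. Fife, L. Peletier, \emph{Saddle solutions of the bistable diffusion equation}, Z. Angew. Math. Phys. 43 (1992).
\bibitem{dPKWY} M. del Pino, M. Kowalczyk, J. Wei, J. Yang, \emph{Interface foliation near minimal submanifolds in Riemannian manifolds with positive Ricci curvature}, Geom. Funct. Anal. 20 (2010).
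\bibitem{DDPS} A. Dey, W. Du, D. Parise, L. Sarnataro, \emph{Second order estimates on transition layers for the Allen--Cahn equation with homogeneous Neumann boundary conditions, Part I}, arXiv:2609.32829.
\bibitem{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).
\bibitem{Gu} M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018).
\bibitem{HT} J. Hutchinson, Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. 10 (2000).
\bibitem{K1} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. 47 (1997).
\bibitem{K2} N. Kapouleas, \emph{Constructions of minimal surfaces by gluing minimal immersions}, in Global Theory of Minimal Surfaces, Clay Math. Proc. 2 (2005).
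\bibitem{K3} N. Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, in Surveys in Geometric Analysis and Relativity, Adv. Lect. Math. 20 (2011).
\bibitem{KL} N. Kapouleas, M. Li, \emph{Free boundary minimal surfaces in the unit three-ball via desingularization of the critical catenoid and the equatorial disc}, J. Reine Angew. Math. 776 (2021).
\bibitem{KW} N. Kapouleas, D. Wiygul, \emph{Minimal surfaces in the three-sphere by desingularizing intersecting Clifford tori}, Math. Ann. 383 (2022).
\bibitem{KS} R. Kohn, P. Sternberg, \emph{Local minimisers and singular perturbations}, Proc. Roy. Soc. Edinburgh A 111 (1989).
\bibitem{Ko} M. Kowalczyk, \emph{On the existence and Morse index of solutions to the Allen--Cahn equation in two dimensions}, Ann. Mat. Pura Appl. 184 (2005).
\bibitem{KLP} M. Kowalczyk, Y. Liu, F. Pacard, \emph{The space of 4-ended solutions to the Allen--Cahn equation in the plane}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).
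\bibitem{LPS} M. Li, D. Parise, L. Sarnataro, \emph{Boundary behaviour of stable Allen--Cahn limit-interfaces in Riemannian manifolds}, arXiv:2610.04833.
\bibitem{MNS} F. Marques, A. Neves, A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. 216 (2019).
\bibitem{MR} S. Montiel, A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481 (1991).
\bibitem{PR} F. Pacard, M. Ritor\'e, \emph{From constant mean curvature hypersurfaces to the gradient theory of phase transitions}, J. Differential Geom. 64 (2003).
\bibitem{SZ} A. Song, X. Zhou, \emph{Generic scarring for minimal hypersurfaces along stable hypersurfaces}, Geom. Funct. Anal. 31 (2021).
\bibitem{TW} Y. Tonegawa, N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012).
\bibitem{Tr} M. Traizet, \emph{Construction de surfaces minimales en recollant des surfaces de Scherk}, Ann. Inst. Fourier 46 (1996).
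\bibitem{W1} B. White, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. 139 (2017).
\bibitem{W2} B. White, \emph{Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents}, arXiv:1901.05148.
\end{thebibliography}

\end{document}
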